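\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Dil}{\mathsf{Dil}}
\newcommand{\thr}{\mathsf{thr}}
\newcommand{\sd}{\mathsf{sd}}
\newcommand{\sk}{\mathsf{sk}}
\newcommand{\Sd}{\mathsf{Sd}}
\newcommand{\Hom}{\mathsf{Hom}}

\begin{document}

\title{An h-principle for $k$-dilation below the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
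\subjclass[2020]{Primary: 53C23, Secondary: 55Q45, 55P65, 55T15}
\keywords{$k$-dilation, stable homotopy groups of spheres, Adams filtration, Goodwillie tower, edgewise subdivision.}

\begin{abstract}
The $k$-dilation of a map is the largest factor by which it stretches $k$-dimensional volumes. Guth proved that essential maps $S^m\to S^{m-1}$ can have arbitrarily small $k$-dilation exactly when $k>(m+1)/2$. We show that, in the stable range, a product of $s$ classes from stems at least $2^s-1$ has representatives of arbitrarily small $k$-dilation as soon as $k\geq m/2^s+2$. Together with a lower bound in terms of Adams filtration, this determines the threshold up to a bounded error for several classes. It is $m/4$ for essential maps $S^m\to S^{m-6}$ and for $\sigma^2$, $\nu^*$ and $\theta_4$, and it is $m/8$ for $\sigma^3$. For more general source manifolds, every ratio $2^{-s}$ occurs.
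\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The \emph{$k$-dilation} of a smooth map $f$ between Riemannian manifolds is $\Dil_k(f)=\sup_x\|\Lambda^kdf_x\|$. Gromov asked what a bound on the $k$-dilation of a map between unit spheres says about its homotopy class \cite{Gromov}. Since $\Dil_k(f)^{1/k}$ decreases with $k$, each homotopy class $\beta$ has a \emph{threshold} $\thr(\beta)$: the least $k$ for which $\beta$ contains smooth maps of arbitrarily small $k$-dilation. Determining it is the Main Question of \cite{Guth}.

Maps between spheres with $\Dil_2<1$ are null-homotopic \cite{TW}. For larger $k$, the main results are due to Guth \cite{Guth}. His h-principle produces maps of arbitrarily small $k$-dilation in every class of $\pi_m(S^n)$, provided that $m>n$ and $k>(m+1)/2$. He also proved that this range is optimal for the classes detected by a Steenrod square, which stably occur only in the stems $1$, $3$ and $7$. Below the middle dimension, he showed that a suspension of a class in $\pi_{q+t}(S^q)$ has small $k$-dilation for $k>qm/(q+t)$. For the generator $\nu^2$ of the $6$-stem, which comes from $\pi_{10}(S^4)$, this gives $k>2m/5$. As noted in \cite{Cheng}, nearly all other homotopy groups of spheres remained open.

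The purpose of this article is to continue the h-principle below $m/2$, and to use it to compute new thresholds. Let $J_c=\tau_{\geq c}\Sph$ be the $c$-connective cover of the sphere spectrum. We say that a stable map $A\to B$ has \emph{$c$-filtration at least $s$} if it factors through $J_c^{\wedge s}\wedge B\to B$. Products of $s$ classes from stems at least $c$ are examples, and many Toda brackets are as well. Our main result says that each step of this filtration halves the upper bound for the threshold, provided that $c$ is large enough.

\begin{introthm}[Theorem \ref{Thm:hprinciple}]\label{Intro:A}
Let $c,s\geq1$ and $r=\min(2^s,c+1)$. Let $M$ be a closed Riemannian manifold of dimension $m\leq 2n-2$, and let $f:M\to S^n$ be a map whose stable class has $c$-filtration at least $s$. If $k\geq m/r+2$, then $f$ is homotopic to smooth maps of arbitrarily small $k$-dilation.
\end{introthm}

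As an application, we obtain the analog of Guth's main theorem for the $6$-stem and for several other classes.

\begin{introthm}[Theorems \ref{Thm:spheres} and \ref{Thm:alls}]\label{Intro:B}
For $m\geq14$, the non-zero element $\nu^2$ of $\pi_m(S^{m-6})\cong\Z/2$ satisfies
$$\lfloor (m+1)/4\rfloor-7\ \leq\ \thr(\nu^2)\ \leq\ \lceil m/4\rceil+2.$$
The threshold is also $m/4+O(1)$ for $\sigma^2$, $\nu^*$ and the Kervaire class $\theta_4$, and it is $m/8+O(1)$ for $\sigma^3$. For each $s\geq1$, there are a closed manifold $B$ and classes of maps $B\times S^L\to S^{q+L}$ with threshold $L/2^s+O(1)$ as $L\to\infty$. In particular, the factor $2^s$ in Theorem \ref{Intro:A} cannot be improved.
\end{introthm}

The lower bounds in Theorem \ref{Intro:B} come from the following companion to Theorem \ref{Intro:A}.

\begin{introthm}[Theorem \ref{Thm:lower}]\label{Intro:C}
Let $M\subseteq\R^N$ be a closed submanifold, let $p$ be a prime, and let $s\geq0$. If the stable class of $\beta\in[M,S^n]$ has Adams filtration at most $s$ at $p$, then $\thr(\beta)\geq\lfloor N/p^s\rfloor-(N-n)$.
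\end{introthm}

We do not answer Guth's question for all classes. For instance, the threshold of $\eta^2$ is not determined here, and we do not know whether the hypothesis on $c$ is necessary.

To prove Theorem \ref{Intro:A}, we collapse a low-dimensional skeleton of a fine grid in the target, and we lift $f$ to the value of a homotopy functor $\Phi^s$ on the quotient $X$. Through dimension $m$, the chains of $\Phi^s(X)$ are assembled from \emph{positive} shifts of the chains of the smash powers of $X$. Refining the grid by a large factor $\Lambda$ therefore multiplies the number of $D$-cells by roughly $\Lambda^{D-1}$, while a $D$-cube has room for $\Lambda^D$ of them. Naturality in $X$ reduces the construction to finitely many universal cells, so that this gain can be iterated with uniform constants.

Several ingredients have earlier sources. Iterations which exploit a surplus of volume go back to Kaufman \cite{Kaufman} and Wenger--Young \cite{WY}, and were applied to maps between spheres in \cite{GHP}. Efficient self-maps of cell complexes are central in \cite{BM}. Making a map take values in a low-dimensional skeleton on part of its domain, and have small derivative elsewhere, is the strategy of Guth's h-principle. The proof of Theorem \ref{Intro:C} uses a variant of Vassiliev's resolutions of discriminants \cite{Vassiliev} and the tropical Cramer rule \cite{RST}. Exponential relations between filtrations of Adams type and polynomial degree appear in work of Podkorytov \cite{Podkorytov} and Kuhn \cite{Kuhn}.

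\medskip
\textbf{Organization of the article.} Section \ref{Sect:prelim} collects the tools we need. Section \ref{Sect:functor} introduces the functor $\Phi$ and describes its chains. Section \ref{Sect:hprinciple} contains our main contribution, the proof of Theorem \ref{Intro:A}. Theorems \ref{Intro:C} and \ref{Intro:B} are proven in Section \ref{Sect:lower}. An index of notation is given at the end.

\medskip
\textbf{Conventions and prerequisites}
\begin{itemize}
\item A space, spectrum or complex is \emph{$d$-connective} if its homotopy (for a complex, its homology) vanishes in degrees less than $d$.
\item For a pointed space or a spectrum $W$, we write $\Z[W]$ for its reduced chain complex, viewed in the derived category $D(\Z)$.
\item Functors on spaces are homotopy functors and send the point to the point. Fibers, cofibers and orbits are homotopical.
\item The \emph{stable class} of $f:M\to S^n$ is the induced stable map $M_+\to S^n$.
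\item We use that $\Dil_l(f)\leq\Dil_k(f)^{l/k}$ for $l\geq k$ \cite[\S 2]{Guth}.
\end{itemize}

\section{Some homotopical and metric prerequisites}\label{Sect:prelim}

This section fixes the two filtrations that we compare, proves an approximation lemma for Lipschitz maps, and recalls two Goodwillie towers.

\subsection{Two filtrations of stable maps}

Let $\overline H$ be the fiber of $\Sph\to H\F_p$. A stable map $A\to B$ has \emph{Adams filtration at least $s$} at $p$ if it factors through $\overline H^{\wedge s}\wedge B$. The $c$-filtration is defined in the same way from the fiber $J_c$ of $\Sph\to R_c:=\tau_{<c}\Sph$. For both notions, the filtration of a composite is at least the sum of the filtrations.

\begin{Lemma}\label{Lem:gap}
If $B$ is a finite spectrum with cells in dimensions at most $d$, and $A$ is $(d+c)$-connective, then every map $A\to B$ has $c$-filtration at least $1$.
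\end{Lemma}
\begin{proof}
The homotopy of $R_c\wedge B$ vanishes in degrees $d+c$ and above. Hence $A\to R_c\wedge B$ is null.
\end{proof}

\subsection{Lipschitz cell complexes}

Let $Z$ be a finite CW complex with one vertex and no $1$-cells, whose characteristic maps are defined on cubes. Give it the largest pseudometric for which all characteristic maps are $1$-Lipschitz. A map out of $Z$ is then $L$-Lipschitz if and only if its composites with all characteristic maps are.

\begin{Def}
We call $Z$ a \emph{Lipschitz complex} if each $D$-cell is attached by a map which is Lipschitz for the pseudometric of the $(D-1)$-skeleton.
\end{Def}

The realization $|X|$ of a finite simplicial set with trivial $1$-skeleton is an example, since simplices are bi-Lipschitz to cubes. In this case we use the $\ell^1$-metric in barycentric coordinates, so that all simplicial maps are $1$-Lipschitz.

\begin{Lemma}\label{Lem:approx}
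Let $Z$ be a Lipschitz complex and $(Q,Q_0)$ a compact polyhedral pair. A map $g:Q\to Z$ which is Lipschitz on $Q_0$ is homotopic relative to $Q_0$ to a Lipschitz map.
\end{Lemma}
\begin{proof}
We induct on the number of cells. Write $Z=Z'\cup[-1,1]^D$, and let $\|z\|$ be the maximum norm on the last cell. The radial retraction $\varrho:Z'\cup\{\|z\|\geq1/2\}\to Z'$ is Lipschitz. Indeed, if $\phi$ is a $1$-Lipschitz function on $Z'$, then $\phi\varrho$ extends over the inner cube with a Lipschitz constant independent of $\phi$, and distances in $Z'$ are computed by such functions. The coordinates on $\{\|z\|\leq3/4\}$ are also Lipschitz for the pseudometric of $Z$, as one sees by cutting them off. Radial expansion of the last cell by the factor $1+\tau$, truncated at the boundary, gives a Lipschitz homotopy $\varrho_\tau:Z\to Z$ from the identity to an extension $\varrho_1$ of $\varrho$.

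Write $Q=Q_1\cup Q_2$ as a union of subpolyhedra with $g(Q_1)\subseteq\{\|z\|<3/4\}$ and $g(Q_2)\subseteq Z'\cup\{\|z\|>2/3\}$. On $Q_1$ the map $g$ takes values in a Euclidean space. After a small homotopy relative to $Q_0$, we may therefore assume that it is Lipschitz on $Q_1$. Then $\varrho_1g$ is Lipschitz on $Q_0\cup Q_1$ and sends $Q_2$ into $Z'$. By induction, we can make it Lipschitz on $Q_2$ without changing it on $Q_0\cup Q_1$. Finally, we undo the Lipschitz homotopy $\varrho_\tau g|_{Q_0}$ using a piecewise linear retraction $Q\times I\to(Q\times\{1\})\cup(Q_0\times I)$.
\end{proof}

\subsection{Two Goodwillie towers}

\begin{thm}[\cite{Arone}, \cite{AK}, \cite{Goodwillie}]\label{Thm:towers}\hfill
\begin{enumerate}
\item The $a$-th layer of the Goodwillie tower of $W\mapsto\Sigma^\infty\Omega W$ is $(\Sigma^{-1}\Sigma^\infty W)^{\wedge a}$. If $W$ is $2$-connective, the fiber of the map to the $a$-th stage is $(a+1)$-connective.
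\item The $a$-th layer of the tower of $E\mapsto\Sigma^\infty\Omega^\infty E$ is $(E^{\wedge a})_{h\Sigma_a}$. If $E$ is $1$-connective, the fiber of the map to the $a$-th stage is $(a+1)$-connective.
\item Finitary $a$-homogeneous functors from pointed spaces to spectra, and the maps between them, are classified by their coefficient spectra with $\Sigma_a$-action.
\end{enumerate}
\end{thm}

The same statements hold after smashing with $H\Z$, with values in $D(\Z)$.

\section{An unstable lift of the $c$-filtration}\label{Sect:functor}

We fix $c\geq1$ and write $J=J_c$ and $R=R_c$. In this section, we realize the $c$-filtration by iterating a functor on spaces, and we describe the chains of the iterates.

\subsection{The functor $\Phi$}

\begin{Def}
For a pointed space $W$, let $\Phi(W)$ be the fiber of the Hurewicz map $W\to\Omega^\infty(R\wedge W)$. Let $\Phi^s$ be its $s$-fold iterate, and let $\pi:\Phi^s(W)\to W$ be the natural map.
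\end{Def}

If $W$ is $w$-connective with $w\geq2$, then so is $\Phi(W)$, because the Hurewicz map is an isomorphism on $\pi_w$.

\begin{Lemma}\label{Lem:lift}
Let $M$ be a CW complex of dimension at most $2n-2$. A map $f:M\to S^n$ whose stable class has $c$-filtration at least $s$ lifts up to homotopy to $\Phi^s(S^n)$.
\end{Lemma}
\begin{proof}
The natural map $\Phi(W)\to\Omega^\infty(J\wedge W)$ is a base change of $W\to\Omega^\infty\Sigma^\infty W$. By Freudenthal's theorem, it is $(2n-1)$-connected when $W$ is $n$-connective, and so is its adjoint. By induction, we get a $(2n-1)$-connected map $\Phi^s(S^n)\to\Omega^\infty(J^{\wedge s}\wedge S^n)$ covering $S^n\to\Omega^\infty\Sigma^\infty S^n$. Both maps induce bijections on homotopy classes of maps from $M$.
\end{proof}

\subsection{The chains of $\Phi^s$}

\begin{Def}\label{Def:built}
Let $F$ be a functor from $2$-connective pointed spaces to $D(\Z)$. We say that $F$ is \emph{built from} a family of such functors if, for every $d$, it has a finite filtration each of whose quotients either belongs to the family or takes $d$-connective values.
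\end{Def}

This notion is transitive, and it is compatible with tensor products of functors with connective values. Put $T(W)=\Sigma^{-1}\Z[W]$.

\begin{Prop}\label{Prop:onestep}
The functor $T\Phi$ is built from the functors $\Sigma^eT^{\otimes a}$ with $a\geq1$ and $e\geq0$, subject to the condition that $e\geq c$ when $a=1$.
\end{Prop}
\begin{proof}
Let $G=\Omega W$ and $H=\Omega^\infty(\Sigma^{-1}R\wedge W)$. The Hurewicz map induces a loop map $G\to H$, and $\Phi(W)$ is the orbit space $H_{hG}$. Since $G_{hG}$ is a point, we have $\Z[\Phi(W)]\simeq N_{hG}$, where $N$ is the cofiber of $\Z[G]\to\Z[H]$. The bar filtration of $N_{hG}$ has quotients $\Sigma^bN\otimes\Z[G]^{\otimes b}$ for $b\geq0$, and their connectivity tends to infinity. By Theorem \ref{Thm:towers}(1), $\Z[G]$ is built from the $T^{\otimes a}$ with $a\geq1$. It thus suffices to show that $N$ is built from the $\Sigma^{e+1}T^{\otimes a}$, with $(a,e)$ as in the statement.

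By Theorem \ref{Thm:towers}, the tower of $N$ converges, and its $a$-th layer is $(N_a\otimes T^{\otimes a})_{h\Sigma_a}$. Here $N_a$ is the cofiber of an equivariant map $\Z\Sigma_a\to\Z[R^{\wedge a}]$ from the group ring. The complex $N_1=\Z[\Sigma J]$ is $(c+1)$-connective.

We claim that every $N_a$ is $1$-connective, that is, that $\Z\Sigma_a\to H_0(R^{\wedge a})=\Z$ is onto. Consider the $a$-th cross effects of $\Z[G]$ and $\Z[H]$ at $(S^2,\dots,S^2)$. Lower layers do not contribute to them, and higher layers are $(a+1)$-connective. Hence the map in question is the one induced on $H_a$ of these cross effects. As $H$ sends wedges to products, its cross effect is $\Z[H(S^2)]^{\otimes a}$. The group $H_a$ of this complex is generated by the Pontryagin product of $a$ classes of degree one. These classes come from $H_1(G)$, and $G\to H$ is a loop map, which proves the claim.

Each $N_a$ has finitely generated homology groups. It therefore has a model by finitely generated free $\Z\Sigma_a$-modules, starting in degree $1$, or in degree $c+1$ if $a=1$. Filtering this model by degree finishes the proof.
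\end{proof}

\begin{Cor}\label{Cor:chains}
The functor $W\mapsto\Z[\Phi^s(W)]$ is built from the functors $\Sigma^{e+1-a}\Z[W^{\wedge a}]$ with $a\geq1$ and $e\geq0$, subject to the condition that $e\geq c$ or $a\geq2^s$.
\end{Cor}
\begin{proof}
Equivalently, $T\Phi^s$ is built from the corresponding $\Sigma^eT^{\otimes a}$. By Proposition \ref{Prop:onestep}, it is built from the $\Sigma^{e_0}(T\Phi^{s-1})^{\otimes b}$ with $e_0\geq c$ or $b\geq2$. By induction, these are built from the functors
$$\Sigma^{e_0+e_1+\dots+e_b}\,T^{\otimes(a_1+\dots+a_b)},$$
where $e_i\geq c$ or $a_i\geq2^{s-1}$ for each $i\geq1$. If the total shift is less than $c$, then $b\geq2$ and all $a_i\geq2^{s-1}$, so that $\sum a_i\geq2^s$.
\end{proof}

\section{Maps of small dilation}\label{Sect:hprinciple}

We now prove the h-principle. We first measure how the chains of a functor grow under subdivision (Subsection \ref{Sub:growth}). We then show that slow growth yields maps with small Lipschitz constants (Subsection \ref{Sub:model}), and we apply this to $\Phi^s$ (Subsection \ref{Sub:proof}). Throughout the section, we fix integers $m\geq1$ and $h\geq2$.

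\subsection{Subcritical functors}\label{Sub:growth}

The edgewise subdivision $\sd_2Z$ of a simplicial set $Z$ has $(\sd_2Z)_d=Z_{2d+1}$. There is a natural homeomorphism $|Z|\cong|\sd_2Z|$ \cite[\S 1]{BHM}. The functor $\sd_2$ preserves products and colimits, and $\sd_2\Delta^d$ is a triangulation of $\Delta^d$ with $2^d$ top simplices. Its $j$-th iterate takes $(\Delta^1)^n$ to the standard triangulation of the cubical grid of mesh $2^{-j}$.

\begin{Notation}
Let $\calC$ be the ordinary category of finite pointed simplicial sets with trivial $(h-1)$-skeleton. For $X\in\calC$, put
$$\sd X=\sd_2X/\sk_{h-1}(\sd_2X)\in\calC,$$
and let $q:|X|\to|\sd X|$ be the natural quotient map. For $U\in\calC$, let $P_U(X)$ be the reduced free abelian group on the pointed set $\Hom(U,X)$.
\end{Notation}

The $P_U$ are projective generators of the category of functors $\calC\to\mathsf{Ab}$ which vanish on the point. We call their direct sums \emph{free}. By the Yoneda lemma, a map $P_U\to P_{U'}\circ\sd^j$ is an element of $P_{U'}(\sd^jU)$, and so it has an $\ell^1$-norm. For a map $S:C\to C'\circ\sd^j$, where $C$ and $C'$ are finitely generated and free, let $\|S\|$ be the largest $\ell^1$-norm of the image of a generator. This norm is submultiplicative.

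\begin{Def}
A functor $F$ from $h$-connective pointed spaces to $D(\Z)$ is \emph{subcritical} if the following conditions hold.
\begin{enumerate}
\item Its restriction to $\calC$ is represented by a bounded below complex $C$ of free functors, with $C_D$ finitely generated for $D\leq m$.
\item The map $F(q)$ is represented by a chain map $S:C\to C\circ\sd$ whose iterates $S^j:C\to C\circ\sd^j$ satisfy
$$\limsup_{j\to\infty}\|S^j|_{C_D}\|^{1/j}<2^D\qquad\text{for all }D\leq m.$$
\end{enumerate}
\end{Def}

\begin{Lemma}\label{Lem:subcritical}
Subcritical functors are closed under extensions. They include the functors with $(m+1)$-connective values, and the functors $X\mapsto\Sigma^e\Z[X^{\wedge a}]$ for $a,e\geq1$.
\end{Lemma}
\begin{proof}
Let $F'\to F\to F''$ be a cofiber sequence whose outer terms have models $(C',S')$ and $(C'',S'')$. Then $F$ is represented by the cone of a chain map $\Sigma^{-1}C''\to C'$. Since $q$ induces a map of cofiber sequences, $F(q)$ is represented by a triangular matrix with diagonal entries $S'$ and $S''$. The exponential growth rate of its iterates is at most the larger of those of $S'$ and $S''$. This proves the first claim. A functor with $(m+1)$-connective values has a free model which vanishes in degrees at most $m$, so it is subcritical.

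Next, consider the Cartesian power $X^a$. Its reduced, unnormalized chain complex is $P_{U_{a,d}}(X)$ in degree $d$, where $U_{a,d}$ is the wedge of $a$ copies of $\Delta^d/\sk_{h-1}\Delta^d$. For any simplicial set $Z$, send a simplex $\Delta^d\to Z$ to the image of the fundamental chain of $\sd_2\Delta^d$. This defines a natural chain map, which represents $|Z|\cong|\sd_2Z|$ by acyclic models. Taking $Z=X^a$ and using that $\sd_2$ preserves products, we obtain a representative of $q$ of norm at most $2^d$ in degree $d$. After a shift by $e\geq1$, the norm in degree $D$ is at most $2^{D-1}$. Thus $\Sigma^e\Z[X^a]$ is subcritical.

Finally, $\Z[X^{\wedge a}]$ is the total cofiber of the cube of complexes $\Z[X^A]$, for $A\subseteq\{1,\dots,a\}$. It has a finite filtration with quotients $\Sigma^{a-|A|}\Z[X^A]$, and we conclude by the first claim.
\end{proof}

\begin{Cor}\label{Cor:subcritical}
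Let $r=\min(2^s,c+1)$. If $r(h-1)\geq m$, then $\Z[\Phi^s(-)]$ is subcritical.
\end{Cor}
\begin{proof}
Consider a functor $\Sigma^{e+1-a}\Z[X^{\wedge a}]$ from Corollary \ref{Cor:chains}. If $a\geq r$, its values are $(a(h-1)+1)$-connective, hence $(m+1)$-connective. If $a<r$, then $a<2^s$, and therefore $e\geq c\geq a$. The shift $e+1-a$ is then positive. Apply Lemma \ref{Lem:subcritical}.
\end{proof}

\subsection{A contracting cell model}\label{Sub:model}

\begin{Prop}\label{Prop:contract}
Let $\Psi$ be a functor from $h$-connective to $2$-connective pointed spaces, with a natural map $\pi:\Psi(W)\to W$. Assume that $\Z[\Psi(-)]$ is subcritical. Let $X\in\calC$, let $M$ be a compact polyhedron of dimension at most $m$, and let $g:M\to\Psi(|X|)$ be a map. Then, for an unbounded set of integers $j$, the composite
$$q^j\pi g:M\longrightarrow|\sd^jX|$$
is homotopic to a map with Lipschitz constant $o(2^j)$.
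\end{Prop}
\begin{proof}
We work with CW functors $E$ on $\calC$ built from cells of the form $\Hom(U,-)\wedge I^D_+$. Such a \emph{universal cell} is attached by a single map $\partial I^D\to E^{(D-1)}(U)$. It contributes one $D$-cell to $E(X)$ for each non-constant map $U\to X$. By the Yoneda lemma, natural maps and homotopies out of $E$ can be constructed one universal cell at a time. The cellular chains $C(E)$ form a complex of free functors. Moreover, a morphism of $\calC$ sends each characteristic map to a characteristic map or to a constant map, so it acts by $1$-Lipschitz maps on each skeleton.

Let $(C,S)$ be the model of $\Z[\Psi]$ given by the hypothesis.

\medskip
\textbf{Step 1:} \emph{We construct a natural weak equivalence $E\to\Psi$, with finitely many universal cells of dimension at most $m$.} We follow Wall \cite{Wall}. Put $E^{(1)}=*$, and suppose that $E^{(D-1)}\to\Psi$ is objectwise $(D-1)$-connected. By the relative Hurewicz theorem, the functor $\pi_D(\Psi,E^{(D-1)})$ is the $D$-th homology of the cone of a chain map $C(E^{(D-1)})\to C$. This cone is a bounded below complex of projectives, and it is exact in degrees less than $D$. Its $D$-th homology is thus a quotient of a direct summand of its term of degree $D$. In particular, it is finitely generated if $D\leq m$. Attach one universal cell for each generator.

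By Lemma \ref{Lem:approx}, we can choose the attaching maps to be Lipschitz for $D\leq m$. Then each $E^{(m)}(X)$ is a Lipschitz complex. By the same lemma, we can represent $\pi$ by a natural map $E\to|-|$ which is Lipschitz on each universal cell of dimension at most $m$. The maps $\pi:E^{(m)}(X)\to|X|$ are then Lipschitz, with a constant independent of $X$.

\medskip
\textbf{Step 2:} \emph{We lift an iterate of $q$ to a cellular map with a small chain map.} Fix inverse homotopy equivalences between $C(E)$ and $C$. Conjugating $S^\ell$ by them gives a chain map $S_\ell:C(E)\to C(E)\circ\sd^\ell$ which represents $\Psi(q^\ell)$. There are constants $C_0\geq1$ and $1\leq\mu<2$, independent of $\ell$, such that
$$\|S_\ell|_{C_D(E)}\|\leq(C_0\mu^\ell)^D\qquad\text{for }2\leq D\leq m.$$
Fix $\ell$ so large that $\lambda:=3\lceil C_0\mu^\ell\rceil$ is less than $2^\ell$.

Lift $\Psi(q^\ell)$ to a natural cellular map $\Sd:E\to E\circ\sd^\ell$. Then $\pi\circ\Sd\simeq q^\ell\circ\pi$, and the cellular chain map of $\Sd$ is chain homotopic to $S_\ell$. All skeleta are simply connected, so every cellular $(D+1)$-chain is represented by a class in $\pi_{D+1}(E^{(D+1)},E^{(D)})$. We use these classes to realize the chain homotopy by a homotopy, one universal cell at a time. We may thus assume that $\Sd$ induces $S_\ell$.

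\medskip
\textbf{Step 3:} \emph{We put $\Sd$ in a standard form on $E^{(m)}$.} We proceed by induction on the dimension. All homotopies preserve the skeleta, and so they do not change the chain map. On a universal cell $(U,D)$, the map $\Sd$ is given by a map of pairs
$$(I^D,\partial I^D)\longrightarrow\big(E^{(D)}(\sd^\ell U),E^{(D-1)}(\sd^\ell U)\big),$$
which is Lipschitz on $\partial I^D$ by induction. By the relative Hurewicz theorem, its homotopy class is a signed sum of at most $(\lambda/3)^D$ characteristic maps.

Divide $I^D$ into $(\lambda/3)^D$ equal cubes and take the middle third of each. These \emph{small cubes} have side $1/\lambda$. After a homotopy relative to $\partial I^D$, we may assume the following.
\begin{itemize}
\item On some of the small cubes, the map is a characteristic map composed with a similarity of ratio $\lambda$.
\item The complement of the interiors of these cubes is sent into $E^{(D-1)}(\sd^\ell U)$.
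\end{itemize}
By Lemma \ref{Lem:approx}, we can make the second map Lipschitz without changing its boundary values. There are finitely many universal cells of dimension at most $m$, so these maps have a common Lipschitz constant $\Lambda\geq1$.

\medskip
\textbf{Step 4:} \emph{We iterate.} Let $L_D(i)$ be the supremum over $X\in\calC$ of the Lipschitz constant of $\Sd^i:E^{(D)}(X)\to E^{(D)}(\sd^{\ell i}X)$. Write $\Sd^{i+1}=\Sd^i\circ\Sd$ and restrict to a cell. By Step 3 and naturality,
$$L_D(i+1)\leq\max\big(\lambda L_D(i),\ \Lambda L_{D-1}(i),\ L_{D-1}(i+1)\big).$$
Since $L_1(i)=0$ and $L_D(0)\leq1$, induction gives $L_D(i)\leq\Lambda^D\lambda^i$.

Finally, lift $g$ to a Lipschitz map $\tilde g:M\to E^{(m)}(X)$. Then $\pi\Sd^i\tilde g$ is homotopic to $q^{\ell i}\pi g$, and its Lipschitz constant is $O(\lambda^i)=o(2^{\ell i})$.
\end{proof}

\subsection{The h-principle}\label{Sub:proof}

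\begin{thm}\label{Thm:hprinciple}
Let $M$, $f$, $r$ and $k$ be as in Theorem \ref{Intro:A}, and let $\varepsilon>0$. Then $f$ is homotopic to a smooth map $f'$ such that, at each point of $M$, either $\operatorname{rank}df'<k$ or $\|df'\|<\varepsilon$. In particular, $\Dil_k(f')\leq\varepsilon^k$.
\end{thm}
\begin{proof}
There is nothing to prove if $k>n$, so assume $k\leq n$. Put $h=k-1$, so that $h\geq2$ and $r(h-1)\geq m$. Let $Y=I^n/\partial I^n$. Identify it up to homotopy with $S^n$ by a smooth map $\kappa:I^n\to S^n$ of degree one which is constant near the boundary. Let $K_j$ be the $(h-1)$-skeleton of the standard triangulation of $\R^n$ of mesh $2^{-j}$. If $X\in\calC$ is the quotient of $(\Delta^1)^n$ by its boundary and its $(h-1)$-skeleton, then $|\sd^jX|=Y/K_j$.

\medskip
\textbf{Step 1:} \emph{We improve the map to $Y/K_j$.} By Lemma \ref{Lem:lift}, the composite $M\to Y\to|X|$ lifts to $\Phi^s(|X|)$. Triangulate $M$ smoothly, and apply Corollary \ref{Cor:subcritical} and Proposition \ref{Prop:contract}. For arbitrarily large $j$, the composite $M\to Y\to Y/K_j$ is homotopic to a map $g_j$ with Lipschitz constant $o(2^j)$.

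Let $M_j$ be the preimage under $g_j$ of the complement $(0,1)^n\setminus K_j$ of the base point. The simplices of the triangulation have Euclidean diameter $O(2^{-j})$. Hence $g_j:M_j\to\R^n$ is locally $\varepsilon_j$-Lipschitz, where $\varepsilon_j\to0$.

\medskip
\textbf{Step 2:} \emph{We return from $Y/K_j$ to the sphere.} Choose a smooth periodic partition of unity $(\phi_v)$ on $\R^n$, with $\phi_v$ compactly supported in the open star of the vertex $v$ of the unit triangulation. Let $\psi_j$ be obtained from $y\mapsto\sum_v\phi_v(y)v$ by rescaling to mesh $2^{-j}$. This smooth map preserves every simplex, and its derivative is bounded independently of $j$. It sends an open neighborhood $O$ of $K_j$ into $K_j$, so its rank on $O$ is at most $h-1$.

Choose a smooth function $\chi:\R^n\to[0,1]$ which is supported in $O$ and equals $1$ near $K_j$. The compact set $\kappa(K_j\cap I^n)$ is not the whole sphere. There is therefore a smooth based homotopy $b_\tau:S^n\to S^n$, starting at the identity, such that $b_1$ sends this set to the base point. Define
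$$\rho_j(y)=b_{\chi(y)}(\kappa\psi_j(y)).$$
This map is homotopic to $\kappa$ relative to $\partial I^n$. It is constant near $K_j\cup\partial I^n$, so it factors through $Y/K_j$, and $\rho_jg_j\simeq f$. On $O$, its rank is at most $h=k-1$. Outside the support of $\chi$, its derivative is bounded by a constant $C_1$ independent of $j$.

\medskip
\textbf{Step 3:} \emph{We smooth.} Extend $\rho_j$ to $\R^n$ by the base point. By convolution and a partition of unity, approximate $g_j|_{M_j}$ uniformly by a smooth map $g':M_j\to\R^n$ with $\|dg'\|\leq2\varepsilon_j$. Let $f'$ be equal to $\rho_jg'$ on $M_j$ and to the base point elsewhere. If the approximation is close enough, $f'$ is constant near $M\setminus M_j$. It is then smooth and homotopic to $\rho_jg_j$. At each point, either its rank is less than $k$, or $\|df'\|\leq2C_1\varepsilon_j$. Take $j$ large.
\end{proof}

\section{The lower bound and exact thresholds}\label{Sect:lower}

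This section shows that Theorem \ref{Thm:hprinciple} is optimal up to a bounded error. Given $f$, we extend a suspension of $f$ over a space of divisors. If $f$ has small dilation, this extension vanishes in cohomology, and Smith theory converts the vanishing into Adams filtration.

We fix a prime $p$, a power $r=p^s$, and a closed submanifold $M\subseteq\R^N$. Let $Q\supseteq M$ be a compact polyhedron contained in a tubular neighborhood of $M$.

\subsection{Two piecewise linear constructions}

The first lemma is the tropical Cramer rule \cite{RST}.

\begin{Lemma}\label{Lem:tropical}
There are a polyhedron $H\subseteq\R^N$ of dimension $N-\lfloor N/r\rfloor$ and a symmetric piecewise linear map $z:(\R^N)^r\to\R^N$ such that $x_i-z(x)\in H$ for all $x=(x_1,\dots,x_r)$ and all $i$.
\end{Lemma}
\begin{proof}
Splitting the coordinates into blocks of size $r$, we may assume that $N=r$. Let $H$ be the set of $y\in\R^r$ for which $\max(0,y_1,\dots,y_r)$ is attained at least twice. Consider the matrix with rows $(x_{i0},x_{i1},\dots,x_{ir})$, where $x_{i0}=0$. Let $m_l$ be the maximum of $\sum_ix_{i,\sigma(i)}$ over the bijections $\sigma:\{1,\dots,r\}\to\{0,\dots,r\}\setminus\{l\}$. Then $\max_l(x_{il}+m_l)$ is the maximal diagonal sum of the square matrix obtained by repeating the $i$-th row. Exchanging the two equal rows shows that it is attained for two values of $l$. Put $z_l=m_0-m_l$.
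\end{proof}

\begin{Lemma}\label{Lem:cluster}
For $\delta>0$, there is a $\Sigma_r$-equivariant piecewise linear map $\varphi=(\varphi_i):(\R^N)^r\to(\R^N)^r$ which fixes the diagonal, moves each coordinate by at most $r\delta$, and satisfies $\varphi_i(x)=\varphi_j(x)$ whenever $|x_i-x_j|\leq\delta$.
\end{Lemma}
\begin{proof}
Work in one coordinate at a time. Sort the $r$ values, keep the smallest one, and replace each gap $u$ between consecutive values by $\max(u-\delta,0)$.
\end{proof}

\subsection{Spaces of divisors}

Let $V$ be the space of polynomial maps $\R^N\to\R^n$ of degree at most $2r-2$, with some Euclidean norm, and let $v=\dim V$. For $i$ dividing $r$, put
$$Z_i=\{(x,g)\in(Q^i/\Sigma_i)\times V\ :\ g(x_1)=\dots=g(x_i)=0\}.$$
Repeating each point $p$ times defines closed embeddings $Z_1\subseteq Z_p\subseteq\dots\subseteq Z_r$. The one-point compactifications $Z_i^+$ are compact semialgebraic sets, so they have semialgebraic triangulations \cite[Prop.\ 2.5.9 and Thm.\ 9.2.1]{BCR}.

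\begin{Lemma}\label{Lem:smith}
The restriction $H^d_c(Z_{pi};\F_p)\to H^d_c(Z_i;\F_p)$ is zero for $d>v$.
\end{Lemma}
\begin{proof}
Let $\gamma\in H^{p-1}(BC_p;\F_p)$ be the Euler class of the reduced regular representation. It is not a zero divisor. We use Steenrod's description of the restriction to the diagonal \cite[Ch.\ VII]{SE}: for a finite pointed complex $A$, the image of
$$\widetilde H^*_{C_p}(A^{\wedge p})\longrightarrow H^*(BC_p)\otimes\widetilde H^*(A)$$
is generated over $H^*(BC_p)$ by the total powers of homogeneous classes $a$. The total power of $a$ is a non-zero multiple of $\gamma^{|a|}\otimes a$, plus terms of higher degree in $\widetilde H^*(A)$. Consequently, if a non-zero element of the image has its lowest component in $H^*(BC_p)\otimes\widetilde H^d(A)$, then this component is divisible by $\gamma^d$.

Let $u\in H^d_c(Z_{pi})$, and let $a$ be its restriction to $Z_i$. Let $Z'\subseteq(Z_i)^p$ be the closed subset where the $p$ polynomials agree. Adding the divisors defines a proper $C_p$-invariant map $Z'\to Z_{pi}$. The pullback of $u$ is a class in $H^d_{C_p,c}(Z')$ whose restriction to the diagonal is $1\otimes a$.

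The set $Z'$ is the zero set of an equivariant map $(Z_i)^p\to V^p/V$. Pulling back the Thom class gives an equivariant class on $(Z_i)^p$ with support in $Z'$. Its product with the previous class lies in $H^*_{C_p,c}((Z_i)^p)$, and restricts on the diagonal to $\pm\gamma^v\otimes a$. If $a\neq0$, the first paragraph with $A=Z_i^+$ shows that $v\geq d$.
\end{proof}

\subsection{The lower bound}

\begin{thm}\label{Thm:lower}
Assume that $1\leq k\leq\lfloor N/p^s\rfloor-(N-n)-1$. There is $\varepsilon>0$ such that the stable class of every smooth map $f:M\to S^n$ with $\Dil_k(f)<\varepsilon$ has Adams filtration at least $s+1$ at $p$.
\end{thm}
\begin{proof}
Extend $f$ to the tubular neighborhood by the normal projection, and identify $S^n$ with $\R^n\cup\{\infty\}$. Choose $\delta$ so small that the maps $\varphi_i$ of Lemma \ref{Lem:cluster} send $Q^r$ into this neighborhood. Below, ``bounded'' means bounded independently of $f$.

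\medskip
\textbf{Step 1:} \emph{We extend a suspension of $f$ over $Z_r^+$.} For $x\in Q^r$, define non-negative polynomials
$$w_i(y)=\prod_{l\neq i}\big(|y-x_l|^2+\max(\delta-|x_i-x_l|,0)\big).$$
They depend on $x$ in a Lipschitz and semialgebraic way. If $w_i(x_j)\neq0$, then $\varphi_i(x)=\varphi_j(x)$. Moreover, $\omega_j=\sum_iw_i(x_j)$ is bounded below by a positive constant. With $z=z(x)$ as in Lemma \ref{Lem:tropical}, define $G(x,g)\in V$ by
$$G(x,g)(y)=g(y+z)+\sum_iw_i(y+z)\,f(\varphi_i(x)).$$
If some $f(\varphi_i(x))$ is infinite, put $G(x,g)=\infty$. For $(x,g)\in Z_r$, we have
\begin{equation}\label{Eq:values}
G(x,g)(x_j-z)=\omega_jf(\varphi_j(x)).
\end{equation}
A bound on $G$ thus gives bounds on all $f(\varphi_j(x))$, and then on $g$. It follows that $G$ is a continuous based map $Z_r^+\to V^+\cong S^v$.

On $Z_1$, we first scale $z$ to $0$, and then deform $\sum_iw_i$ linearly to $1$. This gives a homotopy from $G$ to $(x,g)\mapsto g+f(x)$. In the coordinate $g'=g-g(0)$, which identifies $Z_1^+$ with $Q_+\wedge S^{v-n}$, this map is $g'+f(x)-g'(x)$. Scaling the last term to zero shows that $G|_{Z_1^+}$ is the $(v-n)$-fold suspension of $f|_Q$.

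\medskip
\textbf{Step 2:} \emph{We show that $G$ is zero on integral cohomology if $\varepsilon$ is small.} Fix a semialgebraic triangulation of $Z_r^+$. The preimage of its $v$-skeleton in $Q^r\times V$ is semialgebraic of dimension at most $v$. Decompose it into finitely many smooth semialgebraic strata. We may assume that $z$, the $\varphi_i$ and the $w_i$ are smooth on each stratum, and that the relation $\varphi_i=\varphi_j$ is constant on it. The region $\{|G|<1\}$ lies in a fixed bounded set, in which the strata have finite $v$-dimensional volume.

Consider a stratum of dimension $v$, at a point where $|G|<1$. Choose one index $a$ in each class of the relation $\varphi_i=\varphi_j$. Put $y_a=x_a-z$, and let $W_a$ be the sum of the $w_i(\,\cdot+z)$ over the class of $a$. Then $W_a(y_b)=\delta_{ab}\,\omega_a$. This gives a decomposition
$$V=V_0\oplus\bigoplus_aW_a\R^n,\qquad V_0=\{\xi\in V:\xi(y_a)=0\text{ for all }a\},$$
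whose projections and inclusions are bounded. The $a$-th coordinate of $\xi$ is $\xi(y_a)/\omega_a$.

The only terms of $dG$ which involve $df$ are the $W_a\,d(f\varphi_a)$. Hence the $V_0$-component of $dG$ is bounded. Differentiating \eqref{Eq:values}, we find that its $a$-th component is
$$d(f\varphi_a)+\omega_a^{-1}\big(f(\varphi_a)\,d\omega_a-(\partial_yG)(y_a)\,dy_a\big).$$
The second summand is bounded. Since $y_a$ takes values in $H$, this summand has rank at most $N-\lfloor N/r\rfloor+1\leq n-k$. Choose an orthonormal basis of $\R^n$ in which it has at most $n-k$ non-zero rows, and expand the exterior product of the $n$ rows of the component. Each term contains at least $k$ rows of $d(f\varphi_a)$. For $\varepsilon\leq1$, the $n$-th exterior power of the $a$-th component therefore has norm $O(\varepsilon)$. So the Jacobian of $G$ along the stratum is $O(\varepsilon)$.

By the area formula, the image of the $v$-skeleton meets the unit ball of $V$ in a set of measure $O(\varepsilon)$. For small $\varepsilon$, the restriction of $G$ to the $v$-skeleton is not surjective, and so it is null-homotopic. Hence $G$ is zero on $\widetilde H^v(-;\Z)$.

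\medskip
\textbf{Step 3:} \emph{We raise the Adams filtration.} By Step 2, the stable class of $G$ lifts to $\Sigma^vJ_1$. Suppose that its restriction to $Z_{pi}^+$ lifts to $\Sigma^v\overline H^{\wedge l}\wedge J_1$. The obstruction to lifting it to $\Sigma^v\overline H^{\wedge(l+1)}\wedge J_1$ is a map to $H\F_p\wedge\Sigma^v\overline H^{\wedge l}\wedge J_1$. This spectrum is $(v+1)$-connective, so the obstruction consists of mod $p$ cohomology classes of degrees greater than $v$. By Lemma \ref{Lem:smith}, they vanish on $Z_i^+$.

After $s$ such restrictions, $G|_{Z_1^+}$ lifts to $\Sigma^v\overline H^{\wedge s}\wedge J_1$. The map $J_1\to\Sph$ factors through $\overline H$, so $G|_{Z_1^+}$ has Adams filtration at least $s+1$. By Step 1, the same holds for $f$.
\end{proof}

Theorem \ref{Intro:C} is the contrapositive of this statement.

\subsection{The thresholds of $\nu^2$, $\sigma^2$, $\nu^*$, $\theta_4$ and $\sigma^3$}

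\begin{thm}\label{Thm:spheres}
Let $\alpha$ be a class in the $t$-th stable stem with $(2^s-1)$-filtration at least $s$, and with Adams filtration at most $s$ at the prime $2$. For $m\geq2t+2$, the corresponding element of $\pi_m(S^{m-t})$ satisfies
$$\lfloor(m+1)/2^s\rfloor-t-1\ \leq\ \thr(\alpha)\ \leq\ \lceil m/2^s\rceil+2.$$
This applies with $s=2$ to $\nu^2$, $\sigma^2$, $\nu^*$ and $\theta_4$, and with $s=3$ to $\sigma^3$.
\end{thm}
\begin{proof}
The inequalities are Theorems \ref{Intro:A} and \ref{Intro:C} for $S^m\subseteq\R^{m+1}$. The five classes are detected in the Adams spectral sequence by $h_2^2$, $h_3^2$, $h_2h_4$, $h_4^2$ and $h_3^3$, respectively \cite{MT,Ravenel}. They therefore have the required Adams filtrations.

By Lemma \ref{Lem:gap}, $\nu$ has $3$-filtration at least $1$, and $\sigma$ has $3$-filtration and $7$-filtration at least $1$. This settles the three products. The Toda brackets $\nu^*\in\langle\sigma,2\sigma,\nu\rangle$ \cite{Toda} and $\theta_4\in\langle\sigma,2\sigma,\sigma,2\sigma\rangle$ \cite{MT} give factorizations
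$$S^{18}\to S^7\cup e^{15}\to S^0\qquad\text{and}\qquad S^{30}\to S^7\cup e^{15}\cup e^{23}\to S^0.$$
Lemma \ref{Lem:gap} applies with $c=3$ to each of these four maps.
\end{proof}

\begin{thm}\label{Thm:alls}
For each $s\geq1$, there are a closed manifold $B$, an integer $q$, and classes $\beta_L\in[B\times S^L,S^{q+L}]$ of $(2^s-1)$-filtration at least $s$, such that $\thr(\beta_L)=L/2^s+O(1)$.
\end{thm}
\begin{proof}
Let $c=2^s-1$, and let $\calA$ be the mod $2$ Steenrod algebra. The spectrum $R_c$ has finitely many non-zero homotopy groups, all finitely generated. Hence $H^*(R_c;\F_2)$ is finitely presented over $\calA$ \cite{MR}, and so it is induced from a finite module over some $\calA(l)$. It is then free over the exterior algebra on the Milnor primitive $Q_i$, for any $i>l$.

Let $k(i)$ be the corresponding connective Morava K-theory, whose cohomology is $\calA/\calA Q_i$. The cohomology of $R_c\wedge k(i)$ is free over $\calA$, so this spectrum is a wedge of shifts of $H\F_2$ \cite{Margolis}. The self-map $v_i$ of $k(i)$ is zero in cohomology, so it has $c$-filtration at least $1$. Thus $v_i^s\in\pi_*k(i)$ lifts to $J_c^{\wedge s}\wedge k(i)$, and then to $A\wedge k(i)$ for some finite spectrum $A$ mapping to $J_c^{\wedge s}$. The Adams spectral sequence of $k(i)$ is $\F_2[v_i]$, with $v_i^s$ in filtration exactly $s$. Therefore, $\beta:A\to\Sph$ has Adams filtration at most $s$.

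For large $q$, represent $\Sigma^q\beta$ by a map $A'\to S^q$ from a finite complex. Let $B$ be the boundary of a smooth regular neighborhood of $A'$ in a Euclidean space of large dimension. The projection $B\to A'$ then has a homotopy section. Define $\beta_L$ as the composite $B\times S^L\to A'\wedge S^L\to S^{q+L}$. The first map has a stable section, so $\beta_L$ has Adams filtration at most $s$, and it has $c$-filtration at least $s$ by construction. Since $B$ is a hypersurface, $B\times S^L$ embeds in Euclidean space with codimension one. Theorems \ref{Intro:A} and \ref{Intro:C} now give the result for large $L$.
\end{proof}

\section*{Index of notation}

\begin{center}
\begin{tabular}{lll}
$\calC$ & Finite pointed simplicial sets with trivial $(h-1)$-skeleton & \S\ref{Sub:growth}\\
$\Dil_k$, $\thr$ & $k$-dilation of a map, threshold of a homotopy class & Introduction\\
$\overline H$ & Fiber of $\Sph\to H\F_p$ & \S\ref{Sect:prelim}\\
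$J_c$, $R_c$ & $\tau_{\geq c}\Sph$ and $\tau_{<c}\Sph$ & \S\ref{Sect:prelim}\\
$P_U$ & Free functor on $\calC$ generated at $U$ & \S\ref{Sub:growth}\\
$\Phi(W)$ & Fiber of $W\to\Omega^\infty(R_c\wedge W)$ & \S\ref{Sect:functor}\\
$\sd$, $q$ & Edgewise subdivision modulo the skeleton, and the quotient map & \S\ref{Sub:growth}\\
$\Sd$ & Lift of an iterate of $q$ to the cell model $E$ & \S\ref{Sub:model}\\
$T(W)$ & $\Sigma^{-1}\Z[W]$ & \S\ref{Sect:functor}\\
$Z_i$ & Divisors of degree $i$ with a polynomial map vanishing on them & \S\ref{Sect:lower}
\end{tabular}
\end{center}

\end{document}
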